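\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[left=1in,right=1in,bottom=1.3in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\avg}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Hilbert's nineteenth problem in periodic homogenization]
{Large-scale analyticity and Hilbert's nineteenth problem in nonlinear periodic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}

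\begin{abstract}
We prove the analytic form of Hilbert's nineteenth problem for nonlinear elliptic equations with rapidly oscillating periodic coefficients. If the nonlinearity is uniformly elliptic, analytic in the gradient and H\"older continuous in the periodic variable, then every weak solution is analytic in the macroscopic variable, with bounds independent of the period $\e$. It follows that the two-scale expansion, truncated at an order comparable to $1/\e$, describes every solution up to an error $e^{-c/\e}$. We also obtain doubling inequalities, uniform in $\e$, for the difference of two solutions. The proofs use lattice translations, an algebra of majorants for finite differences, and polynomial interpolation.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the analyticity of solutions in nonlinear periodic homogenization. We study the scalar equations
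\begin{equation}\label{main}
-\nabla\cdot a(x/\e,\nabla u_\e)=0,
\end{equation}
where $0<\e\le 1$, $d\ge2$, and the vector field $a=a(y,p):\R^d\times\R^d\to\R^d$ has the following properties.

\begin{itemize}
\item Ellipticity: for some $\Lambda\in(0,1]$ and all $y,p,\xi\in\R^d$,
\begin{equation}\label{ellip}
\xi\cdot\partial_pa(y,p)\xi\ge\Lambda|\xi|^2,\qquad |\partial_pa(y,p)|\le\Lambda^{-1}.
\end{equation}
\item Periodicity:
\begin{equation}\label{perio}
a(y+n,p)=a(y,p)\qquad\text{for all }n\in\Z^d.
\end{equation}
\item H\"older continuity: for some $\gamma\in(0,1)$,
\begin{equation}\label{holder}
|a(y,0)|\le\Lambda^{-1},\qquad |a(y,p)-a(y',p)|\le\Lambda^{-1}(1+|p|)|y-y'|^\gamma.
\end{equation}
\item Analyticity: with $\T^d=\R^d/\Z^d$,
\begin{equation}\label{anal}
p\mapsto a(\cdot,p)\ \text{ is a real analytic map from $\R^d$ to $C^\gamma(\T^d;\R^d)$}.
\end{equation}
\end{itemize}
The main example is $a=\partial_pL$ with a uniformly convex Lagrangian $L$, for instance $L(y,p)=\frac12|p|^2+b(y)\sqrt{1+|p|^2}$ with $0\le b\in C^\gamma(\T^d)$.

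Hilbert's nineteenth problem asks whether the minimizers of a regular analytic variational integral are analytic. When $L$ does not depend on $y$, the answer is affirmative and comes in two parts. The theorem of De Giorgi and Nash leads to smoothness, and the theory of Bernstein, Hopf, Petrovskii and Morrey leads from smoothness to analyticity; see \cite{GT01,M58}. For \eqref{main}, no bound on $\nabla^2u_\e$ can be uniform in $\e$. The question is whether $u_\e$ is regular once its periodic oscillation has been taken into account.

For linear equations this question goes back to Avellaneda and Lin \cite{AL87,AL89}. For nonlinear equations, Moser and Struwe \cite{MS92} classified the entire solutions of linear growth. Hilbert's problem was formulated in the context of homogenization by Armstrong, Ferguson and Kuusi \cite{AFK21,AFK20}, who solved its first part. They proved large-scale $C^{k,1}$ estimates for every fixed $k$, for a class of random Lagrangians that contains periodic ones. Their argument is an induction over a hierarchy of linearized equations, and it does not control the growth of the constants with $k$.

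The second part has, to our knowledge, been available only for linear equations. Armstrong, Kuusi and Smart \cite{AKS23} proved that solutions of $\nabla\cdot(A(x/\e)\nabla u_\e)=0$ are approximated by polynomials with periodic corrections up to an error $e^{-c/\e}$. Earlier, Kamotski, Matthies and Smyshlyaev \cite{KMS07} had shown that the optimally truncated two-scale expansion is exponentially accurate for linear problems with analytic data, on the torus or in the whole space. For nonlinear problems, two-scale expansions of any fixed order were justified by Cherednichenko and Smyshlyaev \cite{CS04}.

Our first theorem settles the second part for periodic media. For $\alpha\in\mathbb N_0^d$, let $D_\e^\alpha$ be the corresponding product of the difference quotients $\e^{-1}(u(\cdot+\e e_j)-u)$. These quotients annihilate $\e$-periodic functions, so they play the role of macroscopic derivatives. We write $B_r$ for the ball centered at the origin, $Q_r=(-r,r)^d$, $\PP_r=\{z\in\C^d:\max_j|z_j|<r\}$, and $\avg{\cdot}$ for the mean over $y\in\T^d$.

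\begin{theorem}\label{thm.analytic}
Assume \eqref{ellip}--\eqref{anal} and let $K\ge1$. There are $C,c,\theta>0$ and $\gamma_0\in(0,\gamma]$, depending only on $a$ and $K$, with the following property. Let $0<\e\le c$, and let $u_\e\in H^1(B_2)$ be a weak solution of \eqref{main} with $\norm{\nabla u_\e}_{L^2(B_2)}\le K$.
\begin{itemize}
\item[(i)] For all $|\alpha|\le c/\e$,
\begin{equation}\label{est.main}
\norm{D_\e^\alpha\nabla u_\e}_{L^\infty(B_1)}\le C^{|\alpha|+1}|\alpha|!.
\end{equation}
\item[(ii)] There are holomorphic maps $\bar u_\e:\PP_\theta\to\C$ and $V_\e:\PP_\theta\to C^{1,\gamma_0}(\T^d;\C)$, real at real points, such that $\avg{V_\e}=0$,
\begin{equation}\label{est.holo}
\sup_{z\in\PP_\theta}\Big(|\nabla\bar u_\e(z)|+\norm{V_\e(z,\cdot)}_{C^{1,\gamma_0}(\T^d)}\Big)\le C,
\end{equation}
and
\begin{equation}\label{rep}
u_\e(x)=\bar u_\e(x)+\e V_\e(x,x/\e)\qquad\text{for all }x\in Q_\theta.
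\end{equation}
\end{itemize}
\end{theorem}

The second theorem identifies $V_\e$ and the equation satisfied by $\bar u_\e$. Given a macroscopic profile $\bar u$, put $V_0=0$ and $J_0=0$. Define functions $V_k(x,y)$ and fluxes $J_k(x,y)$, periodic in $y$, by
\begin{equation}\label{recursion}
\left\{
\begin{aligned}
&J_{k+1}=a\big(y,\nabla\bar u(x)+\e\nabla_xV_k+\nabla_yV_{k+1}\big),\\
&\nabla_y\cdot J_{k+1}=-\e\nabla_x\cdot\big(J_k-\avg{J_k}\big),\qquad\avg{V_{k+1}}=0.
\end{aligned}\right.
\end{equation}
For each $x$ this is a uniformly monotone cell problem for $V_{k+1}(x,\cdot)$. The function $V_1$ is the usual corrector with slope $\nabla\bar u(x)$, and $\nabla\cdot\avg{J_1}=0$ is the usual homogenized equation. The later steps bring in $\e\nabla^2\bar u(x),\dots,\e^{k-1}\nabla^k\bar u(x)$. Thus $\bar u+\e V_k(x,x/\e)$ is a two-scale expansion of order $k$, and $\nabla\cdot\avg{J_k}=0$ is the associated higher-order homogenized equation.

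\begin{theorem}\label{thm.expansion}
The constants and the function $\bar u_\e$ in Theorem \ref{thm.analytic} can be chosen so that the following holds for $1\le k\le c/\e$. The recursion \eqref{recursion} with $\bar u=\bar u_\e$ defines $V_k$ and $J_k$ as real analytic functions of $x\in Q_\theta$, and
\begin{equation}\label{est.expansion}
\norm{u_\e-\bar u_\e-\e V_k(\cdot,\cdot/\e)}_{W^{1,\infty}(Q_\theta)}
+\norm{\nabla\cdot\avg{J_k}}_{L^\infty(Q_\theta)}\le(Ck\e)^k.
\end{equation}
In particular, for a suitable $k$ comparable to $1/\e$, the left-hand side is at most $Ce^{-c'/\e}$, where $c'=c'(a,K)>0$.
\end{theorem}

No boundary condition is imposed, and nothing is assumed about $u_\e$ except the energy bound. For this reason the profile $\bar u_\e$ depends on $\e$.

Analyticity also gives quantitative unique continuation. For linear equations, a doubling inequality uniform in $\e$ was first proved by Lin and Shen \cite{LS19}, and it was made explicit by Kenig, Zhu and Zhuge \cite{KZZ22}. Armstrong, Kuusi and Smart \cite{AKS21} then showed that a doubling ratio $N$ propagates, with the bound $N^{C\ln\ln N}$, down to the scale $C\e\ln N$. They also observed that this scale cannot be lowered in general for H\"older coefficients. For a nonlinear equation the natural object is the difference of two solutions. It solves a linear equation, but the coefficients of that equation are not periodic, so the results just mentioned do not apply.

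\begin{theorem}\label{thm.doubling}
Assume \eqref{ellip}--\eqref{anal}. Let $0<\e\le1$, and let $u_\e,v_\e$ be weak solutions of \eqref{main} in $B_2$ whose gradients have $L^2(B_2)$ norm at most $K$. Suppose that $w_\e=u_\e-v_\e$ satisfies
\begin{equation}\label{precond}
\norm{w_\e}_{L^\infty(B_1)}\le N\norm{w_\e}_{L^\infty(B_{1/2})}
\end{equation}
for some $N\ge2$. Then the following statements hold with $C=C(a,K)$.
\begin{itemize}
\item[(i)] For $C\e\ln N\le r\le\frac12$,
\begin{equation}\label{est.doubling}
\norm{w_\e}_{L^\infty(B_{2r})}\le N^C\norm{w_\e}_{L^\infty(B_r)}.
\end{equation}
\item[(ii)] If in addition $a=\partial_pL$, and \eqref{anal} holds with $C^{1,\gamma}$ in place of $C^\gamma$, then for $0<r\le\frac18$,
\begin{equation}\label{est.allscales}
\norm{w_\e}_{L^\infty(B_{2r})}\le\exp(N^C)\norm{w_\e}_{L^\infty(B_r)}.
\end{equation}
\end{itemize}
\end{theorem}

We now describe the proof of Theorem \ref{thm.analytic}, with the period rescaled to $1$.

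\begin{itemize}
\item Step 1: On a cube whose size is a small fraction of the macroscopic scale, $\nabla u$ is uniformly close to the gradient of one corrected affine function. Here we follow \cite{MS92} and apply the De Giorgi--Nash estimate to $u(\cdot+e_j)-u$.

\item Step 2: We estimate the finite differences of all orders at once. In the linear case they solve the original equation, a fact used in \cite{AKS23}. In our case they do not, and their products must be controlled in a supremum norm. We use a supremum estimate for the linearized equation that loses $d$ differences of the source term. This loss prevents an induction on the order. However, the differences of all orders are bounded a priori, and the source term is quadratic. We can therefore sum the estimates into one submultiplicative norm and absorb the loss by a continuity argument in the length scale. The weights are a discrete version of the nested domains of Morrey and Nirenberg \cite{MN57}.

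\item Step 3: We interpolate $n\mapsto u(\cdot+n)$ by a polynomial of degree comparable to $1/\e$. By Step 2 it is controlled on a complex polydisc of macroscopic size, which gives \eqref{rep}. The interpolant also solves the two-scale equation up to an exponentially small error. Theorem \ref{thm.expansion} then follows from an iteration on shrinking polydiscs, in the spirit of Neishtadt's averaging theorem \cite{N84}.
\end{itemize}

Periodicity is essential in all three steps, and we make no claim about random media. We also do not treat vector fields that are merely measurable in $y$.

Step 1 is carried out in Section 2, and Step 2 in Section 3. Theorems \ref{thm.analytic} and \ref{thm.expansion} are proved in Section 4, and Theorem \ref{thm.doubling} in Section 5. The constants $C,c,C_i,c_i$ depend only on $a$ and $K$, and they are unchanged if $a$ is translated in $y$. Those without an index may change at each occurrence.

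\section{Approximation by correctors}

If $u_\e$ solves \eqref{main}, then $u(x)=\e^{-1}u_\e(\e x)$ solves
\begin{equation}\label{unit}
\nabla\cdot a(x,\nabla u)=0.
\end{equation}
We work mostly with this equation. Put $Q_r(x)=x+Q_r$, $D_ju=u(\cdot+e_j)-u$ and $D^\alpha=D_1^{\alpha_1}\cdots D_d^{\alpha_d}$.

If $u$ and $v$ solve \eqref{unit}, then $w=u-v$ solves
\begin{equation}\label{diff}
\nabla\cdot(\widetilde A\nabla w)=0,\qquad \widetilde A(x)=\int_0^1\partial_pa(x,\nabla v+t\nabla w)\,dt,
\end{equation}
and $\widetilde A$ obeys the bounds in \eqref{ellip}. By \eqref{perio}, this applies in particular to $w=D_ju$.

We use the Caccioppoli inequality and three further classical results. The first is the De Giorgi--Nash theorem \cite[Chapter 8]{GT01}: there is $\kappa=\kappa(d,\Lambda)>0$ such that a solution of \eqref{diff} in $Q_r(x)$ satisfies
\begin{equation}\label{DG}
\sup_{Q_{r/2}(x)}|w|\le Cr^{-d/2}\norm{w}_{L^2(Q_r(x))},\qquad
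\osc_{Q_s(x)}w\le C\Big(\frac sr\Big)^\kappa\osc_{Q_r(x)}w\quad(0<s\le r).
\end{equation}

The second is the interior $C^{1,\gamma_0}$ estimate \cite{GG84,L88}. Under \eqref{ellip} and \eqref{holder} there is $\gamma_0\in(0,\gamma]$ such that, for a solution of \eqref{unit} in $Q_{2r}(x)$, the norm $\norm{\nabla u}_{C^{\gamma_0}(\overline{Q_r(x)})}$ is bounded in terms of $r$, $d$, $\Lambda$, $\gamma$ and $\norm{\nabla u}_{L^2(Q_{2r}(x))}$. Our hypotheses remain true when $\gamma$ is decreased, so from now on we take $\gamma=\gamma_0$. We write
\begin{equation*}
[f]_x=\sup_{\overline{Q_1(x)}}|f|+\sup_{\substack{y,y'\in\overline{Q_1(x)}\\y\ne y'}}\frac{|f(y)-f(y')|}{|y-y'|^\gamma},
\end{equation*}
with the maximum over the components if $f$ is a vector. For scalar functions, $[fg]_x\le[f]_x[g]_x$.

The third is the Schauder estimate \cite[Chapter 8]{GT01}. If $A$ is elliptic and bounded in $C^\gamma(Q_2(x))$, and $\nabla\cdot(A\nabla w+H)=0$ in $Q_2(x)$, then
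\begin{equation}\label{schauder}
[\nabla w]_x\le C\norm{\nabla w}_{L^2(Q_2(x))}+C\norm{H}_{C^\gamma(Q_2(x))}.
\end{equation}

For $\xi\in\R^d$, the theory of monotone operators provides a unique $\chi_\xi\in H^1(\T^d)$ with $\avg{\chi_\xi}=0$ such that $\phi_\xi(x)=\xi\cdot x+\chi_\xi(x)$ solves \eqref{unit}. It satisfies $\norm{\nabla\chi_\xi}_{L^2(\T^d)}\le C(1+|\xi|)$. Hence $\nabla\phi_\xi$ is bounded in $C^\gamma(\T^d)$ when $\xi$ is bounded.

\begin{lemma}\label{lem.osc}
There is an integer $n_0=n_0(d,\Lambda)\ge3$ such that every solution of \eqref{diff} in $Q_{n_0+1}(x)$ satisfies
\begin{equation*}
\norm{\nabla w}_{L^2(Q_2(x))}\le C\max_j\norm{D_jw}_{L^\infty(Q_{n_0}(x))}.
\end{equation*}
\end{lemma}

\begin{proof}
Denote the maximum by $\mu$. Every point of $Q_{n_0}(x)$ can be moved into $Q_3(x)$ by at most $dn_0$ steps $\pm e_j$ without leaving $Q_{n_0}(x)$. If $n_0$ is large, \eqref{DG} therefore gives
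\begin{equation*}
\osc_{Q_3(x)}w\le\frac12\osc_{Q_{n_0}(x)}w\le\frac12\osc_{Q_3(x)}w+dn_0\mu.
\end{equation*}
So $\osc_{Q_3(x)}w\le2dn_0\mu$, and the Caccioppoli inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem.close}
For each $K_1$ there are $r_0$ and $C$ with the following property. Let $r\ge r_0$, and let $u,v$ solve \eqref{unit} in $Q_r$, with gradients of $L^2(Q_r)$ norm at most $K_1r^{d/2}$. Put $\xi=(D_1u(0),\dots,D_du(0))$. Then $|\xi|\le C$ and
\begin{align}
[\nabla u]_x&\le C&&\text{for }x\in Q_{r/4},\label{close1}\\
[\nabla u-\nabla\phi_\xi]_x&\le C(R/r)^\kappa&&\text{for }x\in Q_R,\ 1\le R\le r/8,\label{close2}\\
[\nabla u-\nabla v]_x&\le Cr^{-1}\norm{u-v}_{L^\infty(Q_r)}&&\text{for }x\in Q_{r/8}.\label{close3}
\end{align}
\end{lemma}

\begin{proof}
We have $\norm{D_ju}_{L^2(Q_{r-1})}\le\norm{\nabla u}_{L^2(Q_r)}$. By \eqref{DG}, $|D_ju|\le C$ in $Q_{r/3}$, and in particular $|\xi|\le C$. Apply Lemma \ref{lem.osc} to $u-\phi_0$, whose differences are those of $u$. This gives $\norm{\nabla u}_{L^2(Q_2(x))}\le C$ for $x\in Q_{r/4}$, and \eqref{close1} follows from the interior $C^{1,\gamma}$ estimate. The same bound holds for $v$ and for $\phi_\xi$.

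Let $w$ be either $u-\phi_\xi$ or $u-v$. For $x\in Q_{r/8}$, the matrix $\widetilde A$ in \eqref{diff} is now bounded in $C^\gamma(Q_2(x))$. By \eqref{schauder} and Lemma \ref{lem.osc},
\begin{equation}\label{grad.diff}
[\nabla w]_x\le C\max_j\norm{D_jw}_{L^\infty(Q_{n_0}(x))}.
\end{equation}
If $w=u-\phi_\xi$, then $D_jw=D_ju-D_ju(0)$. By \eqref{DG} this is at most $C(R/r)^\kappa$ in $Q_{R+n_0}$, which proves \eqref{close2}. If $w=u-v$, then \eqref{DG} and the Caccioppoli inequality give
\begin{equation*}
\sup_{Q_{r/4}}|D_jw|\le Cr^{-d/2}\norm{\nabla w}_{L^2(Q_{3r/4})}\le Cr^{-1}\norm{w}_{L^\infty(Q_r)}
\end{equation*}
when the equation is linear. In the nonlinear case $D_jw$ does not solve a homogeneous equation, and a different argument is needed. We give it in Section 5, immediately before Lemma \ref{lem.cauchy}. The estimate \eqref{close3} is not used until then.
\end{proof}

Scaling back, we find that the solutions in Theorems \ref{thm.analytic} and \ref{thm.doubling} satisfy
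\begin{equation}\label{lip}
\norm{\nabla u_\e}_{L^\infty(B_{3/2})}\le C.
\end{equation}
For small $\e$ this follows from \eqref{close1}, and for the remaining $\e$ from the interior $C^{1,\gamma}$ estimate.

\section{Estimates of finite differences}

In this section we fix $\xi$ in a bounded set, and we write $\phi=\phi_\xi$ and
\begin{equation*}
A(x)=\partial_pa(x,\nabla\phi(x)).
\end{equation*}
The matrix $A$ is elliptic, periodic and H\"older continuous. All constants are uniform in $\xi$.

\subsection{The linearized equation}

Put $\ell=2d+4$.

\begin{lemma}\label{lem.loss}
Let $s\ge1$ be an integer, and let $\nabla\cdot(A\nabla v+H)=0$ in $Q_{(\ell+3)s}(x)$, with $H$ locally of class $C^\gamma$. Then
\begin{equation}\label{est.loss}
[\nabla v]_x\le\frac Cs\norm{v}_{L^\infty(Q_{\ell s}(x))}
+C\sum_{\beta\in\{0,1\}^d}s^{|\beta|}\sup_{x'\in Q_{\ell s}(x)}[D^\beta H]_{x'}.
\end{equation}
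\end{lemma}

\begin{proof}
We may take $x=0$. For any function $g$,
\begin{equation*}
g(y)=\frac1s\sum_{n=0}^{s-1}\Big(g(y+ne_j)-(s-1-n)D_jg(y+ne_j)\Big).
\end{equation*}
Use this identity in each direction, apply the Cauchy--Schwarz inequality, and integrate over $y\in Q_2$. Since the cubes $Q_2(n)$, $n\in\Z^d$, have bounded overlap, we obtain
\begin{equation}\label{sobolev}
\norm{g}_{L^2(Q_2)}\le C\sum_{\beta\in\{0,1\}^d}s^{|\beta|-d/2}\norm{D^\beta g}_{L^2(Q_{3s})}.
\end{equation}

For $0\le i\le d$, put $r_i=(2d+3-2i)s$ and
\begin{equation*}
b_i=s^{i-d/2}\max\big\{\norm{\nabla D^\beta v}_{L^2(Q_{r_i})}:\ \beta\in\{0,1\}^d,\ |\beta|=i\big\}.
\end{equation*}
As $A$ is periodic, $\nabla\cdot(A\nabla D^\beta v+D^\beta H)=0$. The Caccioppoli inequality gives
\begin{equation*}
\norm{\nabla D^\beta v}_{L^2(Q_{r_i})}\le\frac Cs\norm{D^\beta v}_{L^2(Q_{r_i+s})}+C\norm{D^\beta H}_{L^2(Q_{r_i+s})}.
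\end{equation*}
If $|\beta|=i$ and $\beta_j=1$, then $\norm{D^\beta v}_{L^2(Q_{r_i+s})}\le\norm{\nabla D^{\beta-e_j}v}_{L^2(Q_{r_{i-1}})}$. By induction on $i$, each $b_i$ is bounded by the right-hand side of \eqref{est.loss}. Since $r_d=3s$, it remains to apply \eqref{sobolev} to $g=\nabla v$ and to use \eqref{schauder}.
\end{proof}

We next introduce the norms. Fix $R\ge1$. For $t>0$ put
\begin{equation*}
\rho(x)=\min\big\{t,(R-|x|_\infty)_+\big\},\qquad\rho_\alpha(x)=\min_{0\le\beta\le\alpha}\rho(x+\beta),
\end{equation*}
where $\beta$ runs over multi-indices. For $f\in C^\gamma(\overline{Q_{R+1}})$ define
\begin{equation}\label{def.norm}
M_k(f)=\frac1{k!}\max_{|\alpha|=k}\ \sup_{\rho_\alpha(x)>0}\rho_\alpha(x)^k[D^\alpha f]_x,
\qquad \cN_t(f)=\sum_{k=0}^\infty\eta^kM_k(f).
\end{equation}
The constant $\eta\in(0,1)$ will be fixed in Lemma \ref{lem.linear}. Note that $M_0(f)=\sup_{x\in Q_R}[f]_x$ does not depend on $t$, and that $\cN_t(f)=M_0(f)$ if $f$ is periodic.

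\begin{lemma}\label{lem.algebra}
The function $t\mapsto\cN_t(f)$ is continuous, and
\begin{equation}\label{apriori}
\cN_t(f)\le e^{2\eta t}M_0(f).
\end{equation}
For scalar functions, $\cN_t(fg)\le\cN_t(f)\,\cN_t(g)$.
\end{lemma}

\begin{proof}
If $\rho_\alpha(x)>0$, then
\begin{equation}\label{trivial}
[D^\alpha f]_x\le2^{|\alpha|}M_0(f).
\end{equation}
Thus $M_k(f)\le(2t)^kM_0(f)/k!$. This gives \eqref{apriori}, and it shows that the series converges locally uniformly in $t$. Replacing $t$ by $t'>t$ multiplies $\rho$ by a factor between $1$ and $t'/t$, so each $M_k(f)$ is continuous in $t$.

For the product we use the discrete Leibniz formula
\begin{equation*}
D^\alpha(fg)(x)=\sum_{\beta\le\alpha}\binom\alpha\beta D^\beta f(x)\,D^{\alpha-\beta}g(x+\beta).
\end{equation*}
We have $\rho_\alpha(x)\le\rho_\beta(x)$ and $\rho_\alpha(x)\le\rho_{\alpha-\beta}(x+\beta)$. Moreover $\sum_{|\beta|=i}\binom\alpha\beta=\binom{|\alpha|}i$. Hence $M_k(fg)\le\sum_{i=0}^kM_i(f)M_{k-i}(g)$.
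\end{proof}

\begin{lemma}\label{lem.linear}
There are $\eta$ and $C$, independent of $R$ and $t$, with the following property. If $\nabla\cdot(A\nabla w+H)=0$ in $Q_{R+1}$ and $\nabla w,H\in C^\gamma(\overline{Q_{R+1}})$, then
\begin{equation}\label{est.linear}
\cN_t(\nabla w)\le CM_0(\nabla w)+C\cN_t(H).
\end{equation}
\end{lemma}

\begin{proof}
Write $f=\nabla w$. Fix $\alpha$ with $|\alpha|=k\ge1$, and fix $x$ with $\varrho:=\rho_\alpha(x)>0$. Let $s$ be the integer part of $\varrho/(2(\ell+3)k)$. If $s=0$, then \eqref{trivial} gives
\begin{equation*}
\varrho^k[D^\alpha f]_x\le\big(4(\ell+3)k\big)^kM_0(f)\le C^kk!\,M_0(f).
\end{equation*}

Suppose that $s\ge1$, so that $s$ is comparable to $\varrho/k$. The function $\rho$ is $1$-Lipschitz for $|\cdot|_\infty$. With $\varrho'=(1-\frac1{2k})\varrho$, we therefore have
\begin{equation*}
\rho_\alpha\ge\varrho'\ \text{ in }Q_{(\ell+3)s}(x),\qquad
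\rho_{\alpha+\beta}\ge\varrho'\ \text{ in }Q_{\ell s}(x)\quad\text{for }\beta\in\{0,1\}^d.
\end{equation*}
Also $(\varrho/\varrho')^{k+d}\le2^{d+1}$. In particular, $v=D^\alpha w$ is defined in $Q_{(\ell+3)s}(x)$, where it solves $\nabla\cdot(A\nabla v+D^\alpha H)=0$. Choose $j$ with $\alpha_j\ge1$. Then
\begin{equation}\label{onedown}
D^\alpha w(x')=\int_0^1D^{\alpha-e_j}\partial_jw(x'+\tau e_j)\,d\tau,
\end{equation}
so $|v(x')|\le[D^{\alpha-e_j}f]_{x'}$. Lemma \ref{lem.loss} yields
\begin{equation*}
[D^\alpha f]_x\le\frac Cs\,\frac{(k-1)!}{\varrho^{k-1}}M_{k-1}(f)
+C\sum_{i=0}^ds^i\,\frac{(k+i)!}{\varrho^{k+i}}M_{k+i}(H).
\end{equation*}
Multiply by $\varrho^k/k!$, and use $(k+i)!\le Ck^ik!$ for $i\le d$. Combining the two cases, we get a constant $C_1\ge1$ such that
\begin{equation*}
M_k(f)\le C_1^kM_0(f)+C_1M_{k-1}(f)+C_1\sum_{i=0}^dM_{k+i}(H)\qquad(k\ge1).
\end{equation*}
Take $\eta=1/(2C_1)$, multiply by $\eta^k$ and sum. The result is
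\begin{equation*}
\cN_t(f)\le2M_0(f)+\tfrac12\cN_t(f)+C_1(d+1)\eta^{-d}\cN_t(H).
\end{equation*}
Since $\cN_t(f)$ is finite by \eqref{apriori}, this proves \eqref{est.linear}.
\end{proof}

We abbreviate $\cN=\cN_R$. By \eqref{def.norm},
\begin{equation}\label{pointwise}
[D^\alpha f]_x\le\cN(f)\,|\alpha|!\Big(\frac4{\eta R}\Big)^{|\alpha|}\qquad\text{for }x\in Q_{R/2},\ |\alpha|\le R/4.
\end{equation}

\subsection{The nonlinear equation}

By \eqref{anal} and compactness, $\norm{\partial_p^\nu a(\cdot,p)}_{C^\gamma(\T^d)}\le C^{|\nu|+1}\nu!$ on a ball of values of $p$ that contains the range of $\nabla\phi$. Apply this to $\nu$ and to $\nu+e_j$, and recall that $\nabla\phi\in C^\gamma(\T^d)$. It follows that the periodic functions $c_\nu(x)=\partial_p^\nu a(x,\nabla\phi(x))/\nu!$ satisfy $\norm{c_\nu}_{C^\gamma}\le C^{|\nu|+1}$. For small $q$ we have
\begin{equation}\label{def.B}
B(x,q):=a(x,\nabla\phi+q)-a(x,\nabla\phi)=A(x)q+F(x,q),\qquad F(x,q)=\sum_{|\nu|\ge2}c_\nu(x)q^\nu.
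\end{equation}
The series also defines $B$ and $F$ for small $q\in\C^d$. We write $B(f)$ and $F(f)$ for the functions $B(x,f(x))$ and $F(x,f(x))$. Estimating term by term with Lemma \ref{lem.algebra}, we find that
\begin{equation}\label{quadratic}
\cN_t\big(F(f)-F(\tilde f)\big)\le C\big(\cN_t(f)+\cN_t(\tilde f)\big)\cN_t(f-\tilde f)
\qquad\text{if }\cN_t(f),\ \cN_t(\tilde f)\le c.
\end{equation}
The same estimate holds for the norms $[\,\cdot\,]_x$ and $\norm{\cdot}_{C^\gamma(\T^d)}$.

The next theorem is the core of the paper.

\begin{theorem}\label{thm.core}
There are $\delta_0>0$ and $C$, independent of $R\ge1$, with the following property. If $u$ solves \eqref{unit} in $Q_{R+2}$ and $f=\nabla u-\nabla\phi$ satisfies $M_0(f)\le\delta_0$, then
\begin{equation}\label{core1}
\cN(f)+\cN(B(f))\le CM_0(f).
\end{equation}
If $v$ is a second solution in $Q_{R+2}$ with $M_0(\nabla v-\nabla\phi)\le\delta_0$, then
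\begin{equation}\label{core2}
\cN(\nabla u-\nabla v)\le CM_0(\nabla u-\nabla v).
\end{equation}
\end{theorem}

\begin{proof}
Let $\delta=M_0(f)$, which we may assume to be positive. Subtracting the equations for $u$ and $\phi$ gives $\nabla\cdot(Af+F(f))=0$. By Lemma \ref{lem.linear} and \eqref{quadratic}, there is $C_2\ge1$ such that
\begin{equation*}
\cN_t(f)\le C_2\delta+C_2\,\cN_t(f)^2\qquad\text{whenever }\cN_t(f)\le c.
\end{equation*}
If $\delta_0$ is small, then $\cN_t(f)\le3C_2\delta$ implies $\cN_t(f)\le2C_2\delta$. The latter bound holds for small $t$ by \eqref{apriori}. Since $\cN_t(f)$ is continuous in $t$, it holds for all $t>0$. Taking $t=R$ and using \eqref{quadratic} once more, we obtain \eqref{core1}.

Now put $\tilde f=\nabla v-\nabla\phi$. Then $\nabla\cdot\big(A(f-\tilde f)+F(f)-F(\tilde f)\big)=0$. By Lemma \ref{lem.linear}, \eqref{quadratic} and \eqref{core1},
\begin{equation*}
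\cN(f-\tilde f)\le CM_0(f-\tilde f)+C\delta_0\,\cN(f-\tilde f).
\end{equation*}
After decreasing $\delta_0$ we can absorb the last term.
\end{proof}

\begin{remark}
This section uses only the Caccioppoli and Schauder estimates for $A$. Hence Theorem \ref{thm.core} holds, with the same proof, for $C^{1,\gamma}$ solutions of systems, provided that $\nabla\phi\in C^\gamma(\T^d)$ and that $A$ satisfies the Legendre condition. The scalar structure is needed to verify the smallness assumption, as in \eqref{close2}.
\end{remark}

\section{Proof of Theorems \ref{thm.analytic} and \ref{thm.expansion}}

Let $u(x)=\e^{-1}u_\e(\e x)$, and let $\delta\in(0,\delta_0]$ be a small constant. We apply \eqref{close2} with $r=1/(\e\sqrt d)$. It provides a bounded vector $\xi$ and a constant $\theta_1=\theta_1(\delta)>0$ such that
\begin{equation}\label{setup}
R=\theta_1/\e,\qquad f=\nabla u-\nabla\phi_\xi,\qquad M_0(f)\le\delta.
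\end{equation}
In the estimates at the unit scale below, the constants do not depend on $\delta$. We first fix $\delta$ small, and then take $\e$ so small that $R$ is as large as we need.

For $\alpha\ne0$ we have $D^\alpha\nabla u=D^\alpha f$. Thus \eqref{core1} and \eqref{pointwise} give $|D^\alpha\nabla u(0)|\le C|\alpha|!\,(C/R)^{|\alpha|}$ for $1\le|\alpha|\le R/4$. The same argument applies with the origin replaced by any point of $B_{1/\e}$. Together with \eqref{lip}, this proves Theorem \ref{thm.analytic}(i).

\subsection{Interpolation}

For $\zeta\in\C^d$ put $\binom\zeta\alpha=\prod_j\binom{\zeta_j}{\alpha_j}$ and $|\zeta|_1=\sum_j|\zeta_j|$. Since $|\binom{\zeta_j}{i}|$ is at most the coefficient of $\tau^i$ in $(1-\tau)^{-|\zeta_j|}$, we have
\begin{equation}\label{binom}
\sum_{|\alpha|=k}\Big|\binom\zeta\alpha\Big|\le\binom{|\zeta|_1+k-1}k\le\frac{(|\zeta|_1+k)^k}{k!}.
\end{equation}

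\begin{lemma}\label{lem.grid}
Let $m\ge2$ be an integer, and let $G$ be holomorphic near $\overline{\PP_{7m}}$ with values in a Banach space. If $G$ vanishes on $\Z^d\cap Q_m$, then
\begin{equation*}
\sup_{\PP_{2m}}\norm{G}\le C4^{-m}\sup_{\PP_{7m}}\norm{G}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\omega(\tau)=\prod_{|i|<m}(\tau-i)$. By Hermite's formula in each variable, the polynomial that interpolates $G$ on $\Z^d\cap Q_m$ is
\begin{equation*}
\frac1{(2\pi i)^d}\int_{|\tau_1|=\dots=|\tau_d|=7m}G(\tau)\prod_{j=1}^d\Big(1-\frac{\omega(\zeta_j)}{\omega(\tau_j)}\Big)\frac{d\tau_j}{\tau_j-\zeta_j}.
\end{equation*}
This polynomial is zero. Subtract it from Cauchy's formula for $G(\zeta)$, and note that $|\omega(\zeta_j)/\omega(\tau_j)|\le(3m/6m)^{2m-1}$ for $\zeta\in\PP_{2m}$.
\end{proof}

Put $w=u-\phi_\xi-(u-\phi_\xi)(0)$ and $g=B(f)$. Then $\nabla w=f$ and $\nabla\cdot g=0$. Let $h$ be any of the functions $w/R$, $f$ and $g$. By \eqref{core1}, \eqref{pointwise} and \eqref{onedown}, there is $C_3\ge1$ such that
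\begin{equation}\label{h.bound}
[D^\alpha h]_x\le C\delta\,|\alpha|!\,(C_3/R)^{|\alpha|}\qquad\text{for }x\in Q_{R/4},\ |\alpha|\le R/4.
\end{equation}
Let $m$ be the integer part of $R/(22dC_3)$, and put $\mathbf m=(m,\dots,m)$. Define
\begin{equation*}
Ih(\zeta,x)=\sum_{\alpha\in\{0,\dots,2m\}^d}\binom{\zeta+\mathbf m}\alpha D^\alpha h(x-\mathbf m).
\end{equation*}
Newton's interpolation formula states that
\begin{equation}\label{interp}
Ih(n,x)=h(x+n)\qquad\text{for }n\in\Z^d,\ |n|_\infty\le m.
\end{equation}
For $\zeta\in\PP_{8m}$ and $k\le2dm$ we have $|\zeta+\mathbf m|_1+k\le11dm$. Hence \eqref{binom} and \eqref{h.bound} give
\begin{equation}\label{I.bound}
[Ih(\zeta,\cdot)]_x\le C\delta\sum_k\Big(\frac{11dmC_3}R\Big)^k\le C\delta\qquad\text{for }\zeta\in\PP_{8m},\ x\in Q_2.
\end{equation}

Choose a real $\psi\in C_c^\infty(Q_1)$ with $\sum_{n\in\Z^d}\psi(\cdot-n)=1$, and set
\begin{equation*}
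h^n(z,y)=Ih(z-y+n,y-n),\qquad Th(z,y)=\sum_{n\in\Z^d}\psi(y-n)\,h^n(z,y).
\end{equation*}
The function $Th$ is a polynomial in $z$, is periodic in $y$, and is real for real $z$. By \eqref{interp},
\begin{equation}\label{diagonal}
Th(x,x)=h(x)\qquad\text{for }x\in Q_m.
\end{equation}

In the rest of this section, $E$ denotes a number of the form $Ce^{-cR}$, and $O(E)$ denotes a function of $(z,y)$ whose $C^\gamma$ norm in $y$ is at most $E$ for the indicated values of $z$. We take $R$ so large that $E\le\delta$.

\begin{lemma}\label{lem.twoscale}
For $z\in\PP_m$, the functions $Tw/R$, $Tf$ and $Tg$ have $C^\gamma(\T^d)$ norm at most $C\delta$, and
\begin{align}
(\nabla_z+\nabla_y)Tw&=Tf+O(E),\label{T1}\\
(\nabla_z+\nabla_y)\cdot Tg&=O(E),\label{T2}\\
Tg&=B(Tf)+O(E).\label{T3}
\end{align}
The identity \eqref{T2} is meant in the sense of distributions in $y$.
\end{lemma}

\begin{proof}
By periodicity it suffices to consider $y\in\overline{Q_1}$, where only the terms with $|n|_\infty\le1$ contribute. We shall use the following consequence of Cauchy's estimates. If $G(\zeta,y)$ is holomorphic in $\zeta$ and $[G(\zeta,\cdot)]_0\le b$ on $\PP_{2m}$, then $y\mapsto G(z-y,y)$ has norm at most $Cb$ for $z\in\PP_m$. With \eqref{I.bound}, this proves the first assertion.

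By \eqref{interp}, the map $\zeta\mapsto Ih(\zeta+n,\cdot-n)-Ih(\zeta,\cdot)\in C^\gamma(\overline{Q_1})$ vanishes on $\Z^d\cap Q_m$. Lemma \ref{lem.grid} and \eqref{I.bound} give
\begin{equation}\label{shift}
h^n-h^0=O(E),\qquad\text{and hence}\qquad Th=h^0+O(E).
\end{equation}
This remains true for $h=w$, because the extra factor $R$ is absorbed by $E$.

The operator $\nabla_z+\nabla_y$ annihilates functions of $z-y$. Therefore $(\nabla_z+\nabla_y)w^n=f^n$ and $(\nabla_z+\nabla_y)\cdot g^n=0$. Since $\sum_n\nabla\psi(y-n)=0$, we obtain
\begin{align*}
(\nabla_z+\nabla_y)Tw-Tf&=\sum_n\nabla\psi(y-n)\,(w^n-w^0),\\
(\nabla_z+\nabla_y)\cdot Tg&=\sum_n\nabla\psi(y-n)\cdot(g^n-g^0).
\end{align*}
So \eqref{T1} and \eqref{T2} follow from \eqref{shift}.

Finally, the map $\zeta\mapsto Ig(\zeta,\cdot)-B(If(\zeta,\cdot))$ is holomorphic and bounded on $\PP_{8m}$ if $\delta$ is small. It vanishes on $\Z^d\cap Q_m$ by \eqref{interp} and the periodicity of $B$. Lemma \ref{lem.grid} gives $g^0=B(f^0)+O(E)$, and \eqref{T3} follows from \eqref{shift}.
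\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.analytic}(ii)]
Put $\bar w=\avg{Tw}$ and $W_*=Tw-\bar w$. By Lemma \ref{lem.twoscale} and Cauchy's estimates, $\nabla_zTw$ has $C^\gamma(\T^d)$ norm at most $C\delta R/m\le C\delta$ on $\PP_{m/2}$. By \eqref{T1}, the same is true of $\nabla_yTw$. Since $\avg{W_*}=0$, we conclude that
\begin{equation}\label{W.bound}
|\nabla\bar w(z)|+\norm{W_*(z,\cdot)}_{C^{1,\gamma}(\T^d)}\le C\delta\qquad\text{for }z\in\PP_{m/2}.
\end{equation}
Let $\bar u(z)=(u-\phi_\xi)(0)+\xi\cdot z+\bar w(z)$. By \eqref{diagonal},
\begin{equation}\label{rep.unit}
u(x)=\bar u(x)+\chi_\xi(x)+W_*(x,x)\qquad\text{for }x\in Q_m.
\end{equation}
Define $\bar u_\e(z)=\e\bar u(z/\e)$ and $V_\e(z,y)=\chi_\xi(y)+W_*(z/\e,y)$. As $m$ is comparable to $1/\e$, we can choose $\theta>0$, independent of $\e$, with $\theta\le\e m/8$. Then \eqref{est.holo} and \eqref{rep} hold.
\end{proof}

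\subsection{The two-scale expansion}

We need the cell problem for complex data.

\begin{lemma}\label{lem.cell}
There are $\delta_1,\delta_2>0$ with the following property. For $q,H\in C^\gamma(\T^d;\C^d)$ of norm less than $\delta_1$, the problem
\begin{equation}\label{cell}
\nabla_y\cdot\big(B(q+\nabla_yW)+H\big)=0\quad\text{on }\T^d,\qquad\avg W=0,
\end{equation}
has a unique solution with $\norm{W}_{C^{1,\gamma}}\le\delta_2$. The map
\begin{equation*}
S(q,H)=\big(W,B(q+\nabla_yW)\big)\in C^{1,\gamma}\times C^\gamma
\end{equation*}
is holomorphic, has Lipschitz constant at most $C$, and is real for real data.
\end{lemma}

\begin{proof}
Let $\mathcal G H$ be the solution with mean zero of $\nabla\cdot(A\nabla W+H)=0$ on $\T^d$. By the Lax--Milgram lemma and \eqref{schauder}, $\mathcal G$ is bounded from $C^\gamma$ to $C^{1,\gamma}$. The problem \eqref{cell} reads $W=\mathcal G\big(Aq+F(q+\nabla W)+H\big)$. By \eqref{quadratic}, the right-hand side is a $\frac12$-contraction of the ball of radius $\delta_2$ if $\delta_2$ and $\delta_1/\delta_2$ are small. The Picard iterates starting from $0$ are holomorphic in $(q,H)$, are real for real data, and converge uniformly. The Lipschitz bound follows by subtracting two fixed point equations.
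\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.expansion}]
Let $\cK b=\nabla_y\Delta_y^{-1}(b-\avg b)$, which is a bounded operator on $C^\gamma(\T^d)$. For a pair $X=(W,G)$ that depends holomorphically on $z$, put
\begin{equation*}
\norm X_\sigma=\sup_{z\in\PP_\sigma}\big(\norm{W(z,\cdot)}_{C^{1,\gamma}}+\norm{G(z,\cdot)}_{C^\gamma}\big),\qquad
\Phi(X)=S\big(\nabla\bar w+\nabla_zW,\ \cK\nabla_z\cdot G\big).
\end{equation*}

\textbf{Step 1:} The pair $X_*=(W_*,Tg)$ is almost a fixed point of $\Phi$. We have $\norm{X_*}_{m/2}\le C\delta$. So on $\PP_{m/4}$ the arguments of $S$ in $\Phi(X_*)$ have norm at most $C\delta$. Put $q=\nabla\bar w+\nabla_zW_*$. By \eqref{T1} and \eqref{T3},
\begin{equation*}
Tg=B(q+\nabla_yW_*)+O(E).
\end{equation*}
Splitting \eqref{T2} into its mean and the remainder, we get
\begin{equation}\label{mean}
|\nabla_z\cdot\avg{Tg}|\le E,\qquad\nabla_y\cdot\big(Tg+\cK\nabla_z\cdot Tg+O(E)\big)=0.
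\end{equation}
Thus $W_*$ solves \eqref{cell} with $H=\cK\nabla_z\cdot Tg+O(E)$. For small $\delta$, Lemma \ref{lem.cell} gives
\begin{equation}\label{almost}
\norm{X_*-\Phi(X_*)}_{m/4}\le E.
\end{equation}

\textbf{Step 2:} Fix $k\ge1$. Put $X_0=0$ and $X_{j+1}=\Phi(X_j)$, and let
\begin{equation*}
\sigma_j=\frac m4-\frac{jm}{16k},\qquad\mu_j=\norm{X_j-X_*}_{\sigma_j}\qquad(0\le j\le k).
\end{equation*}
Then $\mu_0\le C\delta$. Suppose that $X_j$ is defined on $\PP_{\sigma_j}$. By Cauchy's estimates, the arguments of $S$ in $\Phi(X_j)$ and in $\Phi(X_*)$ differ by at most $Ck\mu_j/m$ on $\PP_{\sigma_{j+1}}$. As long as this quantity is small, $X_{j+1}$ is defined there, and \eqref{almost} gives
\begin{equation*}
\mu_{j+1}\le\frac{C_4k}m\,\mu_j+E.
\end{equation*}
Assume that $k\le m/(2C_4)$. By induction $\mu_j\le\mu_0+2E\le C\delta$, so all $k$ steps are legitimate, and
\begin{equation}\label{mu.k}
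\mu_k\le C\delta\,(C_4k/m)^k+2E.
\end{equation}

\textbf{Step 3:} Write $X_j=(W_j,G_j)$. For $x\in Q_\theta$ and $1\le j\le k$, we claim that
\begin{equation*}
V_j(x,y)=\chi_\xi(y)+W_j(x/\e,y),\qquad J_j(x,y)=a(y,\nabla\phi_\xi(y))+G_j(x/\e,y).
\end{equation*}
Indeed, $\chi_\xi$ and $a(y,\nabla\phi_\xi)$ do not depend on $x$, the latter is divergence free, and $\e\nabla_x=\nabla_z$. So the right-hand sides are real solutions of \eqref{recursion}, and the claim follows from uniqueness for the monotone cell problem.

By \eqref{rep.unit},
\begin{equation*}
u_\e(x)-\bar u_\e(x)-\e V_k(x,x/\e)=\e\,(W_*-W_k)(x/\e,x/\e).
\end{equation*}
Here $x/\e\in\PP_{m/8}$, while $\sigma_k=3m/16$. By Cauchy's estimates, the $W^{1,\infty}(Q_\theta)$ norm of this function is at most $C\mu_k$. Likewise, \eqref{mean} gives
\begin{equation*}
|\nabla_x\cdot\avg{J_k}|\le\e^{-1}\big(C\mu_k/m+E\big).
\end{equation*}
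Since $m$ is comparable to $1/\e$, \eqref{mu.k} bounds the left-hand side of \eqref{est.expansion} by $(Ck\e)^k+Ce^{-c/\e}$. Finally, $(Ck\e)^k\ge\exp(-1/(eC\e))$ for all $k\ge1$. The second term is therefore absorbed by the first when $C$ is increased.
\end{proof}

\section{Doubling inequalities}

\subsection{Differences of solutions}

We first prove the estimate \eqref{close3}, which was postponed in Section 2. It is a Lipschitz estimate for differences of solutions, of the kind obtained for random Lagrangians in \cite{AFK21}. Here it follows from Theorem \ref{thm.core}.

\begin{proof}[Proof of \eqref{close3}]
Let $w=u-v$. We claim that for every $\tau>0$ there are $\lambda\in(0,1)$ and $C_\tau$ such that
\begin{equation}\label{absorb}
[\nabla w]_x\le\frac{C_\tau}\varrho\norm w_{L^\infty(Q_r)}+\tau\sup_{x'\in Q_\varrho(x)}[\nabla w]_{x'}
\end{equation}
whenever $\varrho>0$ and $Q_\varrho(x)\subset Q_{r/5}$.

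If $\varrho$ is bounded by a constant that depends on $\tau$, this follows from \eqref{diff}, \eqref{close1}, \eqref{schauder} and the Caccioppoli inequality. So let $\varrho$ be large, and translate $x$ to the origin. By \eqref{close1}, the estimate \eqref{close2} applies to $u$ and to $v$ in $Q_\varrho$. Given $\delta\in(0,\delta_0/8]$, we may thus choose $\lambda=\lambda(\delta)\le\frac18$ so that, with $R=\lambda\varrho$,
\begin{equation*}
M_0(\nabla u-\nabla\phi_\xi)\le\delta,\qquad M_0(\nabla v-\nabla\phi_{\xi'})\le\delta
\end{equation*}
for some bounded $\xi$ and $\xi'$. Let $b=M_0(\nabla\phi_\xi-\nabla\phi_{\xi'})$. Applying \eqref{grad.diff} to $\phi_\xi-\phi_{\xi'}$, we get $b\le C_5|\xi-\xi'|_\infty$. We take $\delta$ so small that $(4C_5+1)\delta\le\delta_0$.

\textit{Case 1:} $|\xi_j-\xi_j'|>4\delta$ for some $j$. In $Q_R$ we have $|D_jw-(\xi_j-\xi_j')|\le2\delta$. Take $j$ with $|\xi_j-\xi'_j|=|\xi-\xi'|_\infty$, and sum $D_jw$ along the $j$-th axis. This gives $R|\xi-\xi'|_\infty\le C\norm w_{L^\infty(Q_r)}$. Hence
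\begin{equation*}
[\nabla w]_0\le b+2\delta\le C|\xi-\xi'|_\infty\le CR^{-1}\norm w_{L^\infty(Q_r)}.
\end{equation*}

\textit{Case 2:} $|\xi-\xi'|_\infty\le4\delta$. Then $f=\nabla u-\nabla\phi_\xi$ and $\tilde f=\nabla v-\nabla\phi_\xi$ both satisfy $M_0\le(4C_5+1)\delta$. We have $\nabla\cdot(A\nabla w+H)=0$ with $H=F(f)-F(\tilde f)$. By Theorem \ref{thm.core} and \eqref{quadratic}, $\cN(H)\le C\delta M_0(\nabla w)$. Apply Lemma \ref{lem.loss} with $s$ equal to the integer part of $R/(2\ell+6)$, and bound the differences of $H$ by \eqref{pointwise}. We obtain
\begin{equation*}
[\nabla w]_0\le CR^{-1}\norm w_{L^\infty(Q_r)}+C\delta M_0(\nabla w),
\end{equation*}
with $C$ independent of $\delta$. Choosing $C\delta\le\tau$ proves \eqref{absorb} in both cases.

We return to the original coordinates. Let $e(x)=r/5-|x|_\infty$ and $Z=\sup_{x\in Q_{r/5}}e(x)[\nabla w]_x$, which is finite. Use \eqref{absorb} with $\tau=\frac14$ and $\varrho=e(x)/2$. Since $e\ge e(x)/2$ in $Q_\varrho(x)$, we get $Z\le C\norm w_{L^\infty(Q_r)}+Z/2$. This gives \eqref{close3}.
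\end{proof}

\begin{lemma}\label{lem.cauchy}
Let $u,v$ solve \eqref{unit} in $Q_r(x)$, with $|\nabla u|,|\nabla v|\le K_1$, and let $w=u-v$. Then
\begin{equation}\label{est.cauchy}
|D^\alpha w(x)|\le\Big(\frac{C|\alpha|}r\Big)^{|\alpha|}\norm w_{L^\infty(Q_r(x))}\qquad\text{for }1\le|\alpha|\le r/2,
\end{equation}
where $C=C(a,K_1)$.
\end{lemma}

\begin{proof}
Let $x=0$ and $k=|\alpha|$. If $k\ge cr$, it suffices to use $|D^\alpha w(0)|\le2^k\norm w_{L^\infty(Q_r)}$. So let $k<cr$, which forces $r$ to be large. By \eqref{close2}, there is $R\le r/8$, comparable to $r$, such that
\begin{equation*}
M_0(\nabla u-\nabla\phi_\xi)\le\delta_0/2,\qquad M_0(\nabla v-\nabla\phi_{\xi'})\le\delta_0/2
\end{equation*}
for some bounded $\xi,\xi'$. We take $c$ so small that $k\le R/4$.

Let $\mu=M_0(\nabla w)$. If $\mu\le\delta_0/2$, then \eqref{core2} gives $\cN(\nabla w)\le C\mu$. If $\mu>\delta_0/2$, we apply \eqref{core1} to $u$ and to $v$ separately. Periodic functions do not contribute to $M_i$ for $i\ge1$, so $\cN(\nabla w)\le\mu+C\delta_0\le C\mu$ again. Finally, $\mu\le Cr^{-1}\norm w_{L^\infty(Q_r)}$ by \eqref{close3}. Now \eqref{est.cauchy} follows from \eqref{onedown} and \eqref{pointwise}.
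\end{proof}

We also need Taylor's formula on the lattice.

\begin{lemma}\label{lem.taylor}
Let $n\in\Z^d$ and $m\ge0$. Suppose that $|D^\alpha g|\le b$ for all $|\alpha|=m$, at all lattice points of the box with opposite corners $0$ and $n$. Then
\begin{equation*}
\Big|g(n)-\sum_{|\alpha|<m}\binom n\alpha D^\alpha g(0)\Big|\le\binom{|n|_1+m-1}m\,b.
\end{equation*}
\end{lemma}

\begin{proof}
Denote the expression between the bars by $\mathcal R_mg(n)$. The case $m=0$ is the hypothesis. For $m\ge1$ we have $\mathcal R_mg(0)=0$ and $D_j\mathcal R_mg=\mathcal R_{m-1}D_jg$. Join $0$ to $n$ by a lattice path of length $|n|_1$. By induction, the increment of $\mathcal R_mg$ along the $i$-th step is at most $\binom{i+m-2}{m-1}b$ in absolute value. Summing over $1\le i\le|n|_1$ gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm.doubling}}

\begin{proof}[Proof of part (i)]
We may assume that $w_\e$ does not vanish identically in $B_1$. Let $w(x)=w_\e(\e x)/\norm{w_\e}_{L^\infty(B_1)}$ and $R=1/(2\e\sqrt d)$. For $x\in\overline{B_{1/(2\e)}}$, the cube $Q_R(x)$ lies in $B_{1/\e}$, where $|w|\le1$. By \eqref{lip}, the estimate \eqref{est.cauchy} holds for $w$ on every cube contained in $B_{1/\e}$. Put $\Sigma(x,r)=\sup_{Q_r(x)}|w|$.

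We claim that there is $C_0\ge2\sqrt d$ such that, for every integer $m\ge1$,
\begin{equation}\label{three}
\Sigma(x,s)\le\Big(\frac{C_0s}r\Big)^m\Sigma(x,r)+\Big(\frac{C_0s}R\Big)^m\qquad\text{if }4m\le r\le s\le R/2.
\end{equation}
Indeed, any point of $Q_s(x)$ can be written as $y+n$ with $y\in Q_1(x)$, $n\in\Z^d$ and $|n|_\infty<s$. The box with corners $y$ and $y+n$ lies in $Q_s(x)$. Apply Lemma \ref{lem.taylor} to $w(y+\cdot)$. By \eqref{binom} and Lemma \ref{lem.cauchy} on $Q_{r/2}(y)$, the terms of order $k<m$ contribute at most $(Cs/r)^k\Sigma(x,r)$. By Lemma \ref{lem.cauchy} on cubes of radius $R/2$, the remainder is at most $(Cs/R)^m$. This proves \eqref{three}.

Let $s_0=R/(2C_0)$. Taking $s=s_0$ in \eqref{three}, we see that
\begin{equation}\label{lower}
\Sigma(x,s_0)\ge2^{1-m}\quad\Longrightarrow\quad\Sigma(x,r)\ge(r/R)^m\quad\text{for }4m\le r\le s_0.
\end{equation}
With $r=s_0/2$, the conclusion gives $\Sigma(x',s_0)\ge(4C_0)^{-m}$ whenever $|x'-x|\le s_0/2$. By \eqref{precond}, there is a point of $\overline{B_{1/(2\e)}}$ at which $|w|\ge1/N$. It can be joined to the origin by a bounded number of steps of length at most $s_0/2$, and each step multiplies $m$ by a constant. Hence
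\begin{equation}\label{center}
\Sigma(0,s_0)\ge2^{1-m}\qquad\text{for some integer }1\le m\le C\ln N.
\end{equation}
These steps require $8m\le s_0$. This holds whenever the range of $r$ in \eqref{est.doubling} is nonempty, provided the constant there is large.

Let $4m\le r\le s_0$. We apply \eqref{three} with $s=2\sqrt d\,r$, and use \eqref{lower} to bound the last term. This gives
\begin{equation*}
\sup_{B_{2\sqrt dr}}|w|\le\Sigma(0,2\sqrt d\,r)\le2(2\sqrt d\,C_0)^m\,\Sigma(0,r)\le N^C\sup_{B_{\sqrt dr}}|w|.
\end{equation*}
For $s_0<r\le R$, the inequality between the two outer terms follows from \eqref{center} and $|w|\le1$. Scaling back, we obtain \eqref{est.doubling}.
\end{proof}

\begin{proof}[Proof of part (ii)]
Below the scale $\e\ln N$ we use the frequency function of Garofalo and Lin \cite{GL86}, as is done for linear equations in \cite{KZZ22,AKS21}. We need its consequence in the explicit form of \cite[Section 3]{KZZ22}. Suppose that $\widetilde A$ is symmetric and elliptic in $B_1$, with Lipschitz constant at most $\Gamma\ge1$. If $\nabla\cdot(\widetilde A\nabla w)=0$ and $\norm w_{L^\infty(B_1)}\le M\norm w_{L^\infty(B_{1/2})}$ with $M\ge2$, then
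\begin{equation}\label{GL}
\norm w_{L^2(B_r)}\le M^{Ce^{C\Gamma}}\norm w_{L^2(B_{r/2})}\qquad\text{for }0<r\le\tfrac12.
\end{equation}

Under the additional hypothesis we may differentiate \eqref{unit}. The Schauder estimate and \eqref{lip} then give $|\nabla^2u_\e|+|\nabla^2v_\e|\le C/\e$ in $B_1$. So $w_\e$ solves a linear equation in $B_1$ whose coefficient matrix is symmetric and has Lipschitz constant at most $C/\e$.

Let $C_6$ be the constant in part (i), and put $r_1=\min\{1,8C_6\e\ln N\}$. Then
\begin{equation*}
\norm{w_\e}_{L^\infty(B_{r_1})}\le N^C\norm{w_\e}_{L^\infty(B_{r_1/2})},
\end{equation*}
by part (i) if $r_1<1$, and by \eqref{precond} if $r_1=1$. After rescaling $B_{r_1}$ to $B_1$, we can apply \eqref{GL} with $M=N^C$ and $\Gamma=C\ln N$. Two applications, together with the local boundedness estimate, give \eqref{est.allscales} for $r\le r_1/8$. The remaining radii, if there are any, are covered by part (i).
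\end{proof}

\begin{thebibliography}{KMS07}

\bibitem[AFK20]{AFK20} S. Armstrong, S. J. Ferguson and T. Kuusi, \emph{Higher-order linearization and regularity in nonlinear homogenization}, Arch. Ration. Mech. Anal. \textbf{237} (2020); arXiv:1910.03987.

\bibitem[AFK21]{AFK21} S. Armstrong, S. J. Ferguson and T. Kuusi, \emph{Homogenization, linearization and large-scale regularity for nonlinear elliptic equations}, Comm. Pure Appl. Math. \textbf{74} (2021); arXiv:1805.00467.

\bibitem[AKS21]{AKS21} S. Armstrong, T. Kuusi and C. Smart, \emph{Optimal unique continuation for periodic elliptic equations on large scales}, arXiv:2107.14248.

\bibitem[AKS23]{AKS23} S. Armstrong, T. Kuusi and C. Smart, \emph{Large-scale analyticity and unique continuation for periodic elliptic equations}, Comm. Pure Appl. Math. \textbf{76} (2023); arXiv:2005.01199.

\bibitem[AL87]{AL87} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987).

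\bibitem[AL89]{AL89} M. Avellaneda and F.-H. Lin, \emph{Un th\'eor\`eme de Liouville pour des \'equations elliptiques \`a coefficients p\'eriodiques}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{309} (1989).

\bibitem[CS04]{CS04} K. D. Cherednichenko and V. P. Smyshlyaev, \emph{On full two-scale expansion of the solutions of nonlinear periodic rapidly oscillating problems and higher-order homogenised variational problems}, Arch. Ration. Mech. Anal. \textbf{174} (2004).

\bibitem[GG84]{GG84} M. Giaquinta and E. Giusti, \emph{Global $C^{1,\alpha}$-regularity for second order quasilinear elliptic equations in divergence form}, J. Reine Angew. Math. \textbf{351} (1984).

\bibitem[GL86]{GL86} N. Garofalo and F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. \textbf{35} (1986).

\bibitem[GT01]{GT01} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

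\bibitem[KMS07]{KMS07} V. Kamotski, K. Matthies and V. P. Smyshlyaev, \emph{Exponential homogenization of linear second order elliptic PDEs with periodic coefficients}, SIAM J. Math. Anal. \textbf{38} (2007), 1565--1587.

\bibitem[KZZ22]{KZZ22} C. E. Kenig, J. Zhu and J. Zhuge, \emph{Doubling inequalities and nodal sets in periodic elliptic homogenization}, Comm. Partial Differential Equations \textbf{47} (2022).

\bibitem[L88]{L88} G. M. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. \textbf{12} (1988).

\bibitem[LS19]{LS19} F. Lin and Z. Shen, \emph{Nodal sets and doubling conditions in elliptic homogenization}, Acta Math. Sin. (Engl. Ser.) \textbf{35} (2019).

\bibitem[M58]{M58} C. B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I}, Amer. J. Math. \textbf{80} (1958).

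\bibitem[MN57]{MN57} C. B. Morrey and L. Nirenberg, \emph{On the analyticity of the solutions of linear elliptic systems of partial differential equations}, Comm. Pure Appl. Math. \textbf{10} (1957).

\bibitem[MS92]{MS92} J. Moser and M. Struwe, \emph{On a Liouville-type theorem for linear and nonlinear elliptic differential equations on a torus}, Bol. Soc. Brasil. Mat. \textbf{23} (1992).

\bibitem[N84]{N84} A. I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. \textbf{48} (1984).

\end{thebibliography}

\end{document}
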